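\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\fb}{{\mathfrak{b}}}
\newcommand{\fn}{{\mathfrak{n}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{{\bar\partial}}
\newcommand{\half}{{\tfrac{1}{2}}}
\let\eps=\epsilon
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
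\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Pairs of pants and surface group representations]
{Pairs of pants determine surface group representations up to finite ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a semisimple complex representation of a closed surface group, of
any degree, is determined up to boundedly many possibilities by its traces on
loops lying in embedded pairs of pants. This is the non-abelian form of a
theorem of Boggi, Putman and Salter on the homology of finite covers. Pairs of
pants cannot be replaced by simple closed curves, and the finite ambiguity
cannot be removed. We deduce the result from a theorem on the monodromy of
degenerating families of curves, which depends on a differential inequality for
the energy of harmonic metrics along isotropic subvarieties of character
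varieties.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}   \label{sec:intro}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental
group $\pi$. A \emph{pair of pants} in $\Sigma$ is an embedded sphere with three
holes none of whose boundary circles bounds a disc in $\Sigma$. We call
$w\in\pi$ a \emph{pants element} if it is freely homotopic to a loop in some
pair of pants. Powers of simple closed curves are examples.

It is classical that a semisimple representation $\pi\to\SL_2(\CC)$ is
determined by its traces on simple closed curves (see \cite{GX}). In higher
degree this fails badly. Koberda--Santharoubane \cite{KS} found representations
with infinite image in which all simple closed curves have finite order. By work
of Malestein--Putman \cite{MP} and, for closed surfaces, of Klukowski \cite{Kl},
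the rational homology of a finite cover need not be spanned by lifts of simple
closed curves. This gives positive dimensional families of representations which
simple closed curves do not distinguish (see Remark~\ref{rem:simple}).

One is thus led to ask whether a representation is controlled by its restrictions
to proper subsurfaces, and if so, how small these can be taken. For the homology
of finite covers this was a question of Kent. It was answered by
Boggi--Putman--Salter \cite{BPS}, who showed that lifts of pants elements always
span the rational homology. That statement concerns representations induced from
linear characters of subgroups of finite index. Our main result settles the
corresponding problem for arbitrary representations.

\begin{thm}   \label{thm:pants}
 For every $d\ge1$ there exist a finite set $W\subset\pi$ of pants elements and
 an integer $c$ with the following property: at most $c$ isomorphism classes of
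 semisimple representations $\pi\to\GL_d(\CC)$ have any prescribed traces on~$W$.
\end{thm}

The proof occupies Sections~\ref{sec:char}--\ref{sec:fam}. One cannot take $c=1$
in general, see Remark~\ref{rem:notinj}.

See Bridgeman--Canary--Labourie \cite{BCL} for a proof that simple closed curves
already distinguish Hitchin representations from one another when $g\ge3$. That
argument relies on the special properties of Hitchin representations. The
difficulty in Theorem~\ref{thm:pants} comes from the opposite kind of
representation, whose restrictions to all pairs of pants have large centralizers.
Such a representation can be bent along any given pants decomposition, and we
have to show that no deformation is a bending for all of them at once.
\vskip 1pc

We obtain Theorem~\ref{thm:pants} from a statement about families of curves. Let
$B$ be a smooth connected complex algebraic curve, not necessarily complete, let
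$0\in B$ and put $B^*=B\setminus\{0\}$. Let $\cX\to B$ be a flat proper family of
curves whose fibres over $B^*$ are smooth and connected of genus $g$, and whose
fibre over $0$ is singular with only nodes as singularities. Identify $\Sigma$
with a fibre near~$0$. Removing disjoint open annuli around the vanishing cycles
leaves compact connected surfaces $P_1,\ldots,P_m$, one for each component of the
singular fibre. We call them the \emph{pieces} of $\Sigma$. The group
$\Gamma=\pi_1(B^*)$ acts on $\Sigma$ up to isotopy, and we set
$$\cW:=\{w\in\pi\mid w\text{ is freely homotopic into }\gamma(P_i)
  \text{ for some }\gamma\in\Gamma,\ 1\le i\le m\}.$$

\begin{thm}   \label{thm:fam}
 For any such family and any $d\ge1$, the conclusion of Theorem~\ref{thm:pants}
 holds for some finite subset $W\subset\cW$.
\end{thm}

For $d=1$ this says that the translates of the $H_1(P_i,\QQ)$ span
$H_1(\Sigma,\QQ)$, which follows from Deligne's semisimplicity theorem
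\cite[Thm.~4.2.6]{De}. Statements of a similar kind for representations which
extend to the total space $\cX$ are familiar from work on the Shafarevich
conjecture, see Lasell--Ramachandran \cite{LR} and Eyssidieux \cite{Ey}. They
rest on pluriharmonic maps defined on the total space. No such map is available
here, since our representations are not assumed to be fixed by the monodromy.

Our main tool is the energy $E(t,y)$ of the harmonic metric on an irreducible
local system $y$, computed in the complex structure of the fibre over
$t=s_1+is_2$. It is plurisubharmonic in $y$ by Hitchin \cite{Hi}, and in $t$ by
Toledo \cite{To}. We show that if $y$ is confined to a subvariety $Y$ which is
isotropic for Goldman's symplectic form, then
$$\sum_{k=1}^2\frac{\partial^2E}{\partial s_k^2}\ \ge\
  \sum_{k=1}^2\Bigl|\,\db_Y\frac{\partial E}{\partial s_k}\Bigr|^2,$$
the norm being taken in the Levi form of $E$ on $Y$. By a variant of Berndtsson's
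curvature computation \cite{Be}, this makes the logarithms of certain
determinants of Bergman kernels on $Y$ subharmonic in $t$. A counterexample to
Theorem~\ref{thm:fam} then produces a non-constant subharmonic function on $B^*$
which is bounded above, and there is no such function.

Since the bound in Theorem~\ref{thm:pants} is uniform, it has arithmetic
consequences:

\begin{cor}   \label{cor:arith}
 Let $W$ and $c$ be as in Theorem~\ref{thm:pants}.
 \begin{enumerate}[\rm(a)]
  \item For any representation $\pi\to\GL_d(\CC)$, the field generated by all
   traces has degree at most $c$ over the field generated by the traces on $W$.
  \item The conclusion of Theorem~\ref{thm:pants} holds, with the same $W$ and
   $c$, over every algebraically closed field of sufficiently large
   characteristic.
 \end{enumerate}
\end{cor}

Here is the plan of the paper. In Section~\ref{sec:char} we show that the sets to
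be proved finite are isotropic and have bounded degree. The differential
inequality is established in Section~\ref{sec:var}, and the growth of the energy
is estimated in Section~\ref{sec:growth}. Section~\ref{sec:berg} contains the
results on Bergman determinants. These ingredients are combined in
Section~\ref{sec:fam}. In the last section we prove Corollary~\ref{cor:arith},
pass to reductive groups and to Fuchsian groups, and give the examples showing
that Theorem~\ref{thm:pants} is sharp.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Character varieties}   \label{sec:char}

Until the end of the proof of Theorem~\ref{thm:fam} we fix a family $\cX\to B$ as
in the introduction.

Let $X_d$ be the affine variety of isomorphism classes of semisimple
representations $\pi\to\GL_d(\CC)$. Fix a finite generating set $S=S^{-1}$ of
$\pi$. By Procesi \cite{Pr} the conjugation invariants of tuples of
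$d\times d$-matrices indexed by $S$ are generated by the traces of finitely many
non-empty words. We use these traces to embed $X_d$ as a closed subvariety in some
$\CC^L$, and we put
$$r(y):=\log(3+|y|)\qquad(y\in\CC^L).$$
The group $\Gamma$ acts on $X_d$ by algebraic automorphisms.

The irreducible representations form a smooth open subset of $X_d$. If $(V,D)$ is
the flat bundle belonging to one of them, then the tangent space there is
$H^1(\Sigma,\End V)$, with the symplectic form
$$\omega(a,a')=\int_\Sigma\tr(a\wedge a'),$$
see Goldman \cite{Go}. A smooth subvariety of the irreducible locus is
\emph{isotropic} if $\omega$ vanishes on its tangent spaces.

A holomorphic family of representations, with parameter $z$ near $0$, defines flat
bundles $V_z$ whose transition matrices depend holomorphically on $z$. Patching
the identity maps of the charts with a partition of unity gives smooth
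isomorphisms $V_0\to V_z$, holomorphic in $z$. So we may view the family as a
holomorphic family $D_z$ of flat connections on a fixed bundle. If the
representations are block upper triangular with constant diagonal blocks, then
these isomorphisms respect the filtrations and induce the identity on the graded
bundles.

We call two points of $X_d$ equivalent if their traces agree on $\cW$, and refer
to the equivalence classes as \emph{$\cW$-classes}. They are permuted by $\Gamma$.

\begin{lem}   \label{lem:classes}
 Let $d\ge1$.
 \begin{enumerate}[\rm(a)]
  \item There is a finite set $W_d\subset\cW$ such that the $\cW$-classes are the
   fibres of the trace map $X_d\to\CC^{W_d}$.
  \item There is an integer $c_d$ such that the degrees of the irreducible
   components of any $\cW$-class have sum at most $c_d$.
  \item If all $\cW$-classes in $X_e$ are finite for all $e<d$, then each
   $\cW$-class in $X_d$ contains only finitely many reducible representations.
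 \end{enumerate}
\end{lem}

\begin{proof}
The equivalence relation is a closed subset of $X_d\times X_d$, so finitely many
of its defining equations suffice. This gives (a). Each class is then cut out in
$\CC^L$ by a fixed number of equations of bounded degree, and (b) follows from
B\'ezout's inequality \cite[Ex.~12.3.1]{Fu}.

Since $\cW$ is closed under taking powers, the eigenvalues of any $w\in\cW$ are
constant on a class. So for the direct summands of degree $e<d$ of the members of
a given class there are only finitely many possible traces on $W_e$. These
summands thus lie in finitely many $\cW$-classes, whence (c).
\end{proof}

The next result would be easy if the restrictions to the pieces were semisimple.
In general we use relative positions of flags, as in the proof that the Steinberg
variety is Lagrangian (see \cite[\S3.3]{CG}).

\begin{prop}   \label{prop:iso}
 Let $\bar Y$ be an irreducible component of a $\cW$-class which contains an
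 irreducible representation. Then $\bar Y$ has a smooth affine dense open subset
 $Y$ which consists of irreducible representations and is isotropic.
\end{prop}

\begin{proof}
The composition factors of the restriction to $\pi_1(P_i)$ are the same for all
points of $\bar Y$. For each $i$ choose an ordering of them, and let $\theta_i$ be
the corresponding block diagonal representation. Consider the variety of tuples
$(\rho,g_1,\ldots,g_m)$, where $\rho$ is irreducible with class in $\bar Y$, and
$g_i\in\GL_d(\CC)$ conjugates the restriction of $\rho$ to $\pi_1(P_i)$ into block
upper triangular form with diagonal part $\theta_i$. As the orderings vary, these
finitely many varieties cover the irreducible points of $\bar Y$.

For each boundary circle of $P_i$ fix a complete flag of $\CC^d$ which refines the
standard block flag and is stable under the image of that circle under
$\theta_i$. It is then stable under every block upper triangular matrix with the
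same diagonal part. Thus a tuple as above determines, on each of the annuli
joining the pieces, two complete flags of flat subbundles, one coming from each
end. We stratify our varieties according to the relative positions of these pairs
of flags. Some smooth locally closed subvariety $Z$ of some stratum dominates
$\bar Y$. By generic smoothness there is a smooth affine dense open subset
$Y\subseteq\bar Y$ each of whose points is the image of a point of $Z$ at which
$Z\to\bar Y$ is a submersion.

Fix such a point of $Z$, with flat bundle $(V,D)$. Let $P_i^+$ be obtained from
$P_i$ by attaching to each boundary circle a copy of the adjacent annulus. Over
$P_i^+$ let $\fn_i\subset\End V$ be the flat subbundle of endomorphisms strictly
lowering the given composition series. A curve in $Z$ through our point gives flat
connections $D_z=D+za+\cdots$ on $V$. By the remarks preceding
Lemma~\ref{lem:classes} it also gives gauge transformations $k_i(z)=1+z\xi_i+\cdots$
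over $P_i^+$ which carry the flags at $0$ to the flags at $z$, and for which
$k_i(z)^{-1}D_zk_i(z)-D$ has values in $\fn_i$. Hence $a+D\xi_i$ has values in
$\fn_i$.

Now let $A$ be one of the annuli. Write $\xi,\xi'$ for the sections just obtained
from its two ends, and $\fb,\fb'\subset\End V|_A$ for the stabilizers of the two
flags. The pair of flags stays in one orbit of the general linear group, so
$\xi-\xi'$ is a section of the flat subbundle $\fb+\fb'$. Thus there is a smooth
section $\eta$ over $A$ with $\eta-\xi$ in $\fb$ and $\eta-\xi'$ in $\fb'$.
Define a global section $\hat\xi$ of $\End V$ as follows. It equals $\xi_i$ near
$P_i$, it equals $\eta$ near the middle circle of $A$, and on the two halves of
$A$ it is a convex combination of $\eta$ with $\xi$, respectively with $\xi'$.
Then $\hat a:=a+D\hat\xi$ is cohomologous to $a$. It has values in $\fn_i$ near
$P_i$, in $\fb$ on one half of $A$, in $\fb'$ on the other half, and in
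$\fb\cap\fb'$ near the middle circle.

Taking diagonal entries defines flat maps $\fb\to\CC^d$ and $\fb'\to\CC^d$. A
basis adapted to both flags shows that these agree on $\fb\cap\fb'$ up to a fixed
permutation. So the diagonal entries of $\hat a$ fit together to closed scalar
$1$-forms $\zeta_1,\ldots,\zeta_d$ on $A$ which vanish near $\partial A$. Let
$\hat a'$ and $\zeta_j'$ belong to a second curve in $Z$ through the same point.
Then $\tr(\hat a\wedge\hat a')$ is zero on the pieces and equals
$\sum_j\zeta_j\wedge\zeta_j'$ on $A$. Each $\zeta_j$ has period zero, so is exact,
and $\int_A\zeta_j\wedge\zeta'_j=0$ by Stokes' theorem. Therefore
$\omega(a,a')=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Second variation of the energy}   \label{sec:var}

Here we prove the differential inequality stated in the introduction. It holds for
any isotropic subvariety.

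Let $\tilde B$ be the universal cover of $B^*$. Each $t\in\tilde B$ defines a
complex structure on $\Sigma$ up to isotopy. Given a Hermitian metric $h$ on a
flat bundle $(V,D)$, write $D=D^h+\Psi$, where $D^h$ is a unitary connection and
$\Psi$ is a $1$-form with values in the Hermitian endomorphisms. The
\emph{energy} of $h$ is
$$\|\Psi\|^2=\int_\Sigma\tr(\Psi\wedge*\Psi).$$
In a flat frame $\Psi=-\half h^{-1}dh$. So this is the Dirichlet energy of $h$,
viewed as an equivariant map from the universal cover of $\Sigma$ to the space
$\cH$ of positive definite Hermitian forms on $\CC^d$, with its invariant metric of
non-positive curvature.

If $(V,D)$ is irreducible, then by Corlette's theorem \cite{Co} it carries a smooth
harmonic metric, unique up to a constant factor. By convexity this metric minimizes
the energy among all Lipschitz metrics. We write $E(t,y)$ for the minimum, where
$y\in X_d$ is the class of $(V,D)$. Clearly
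\begin{equation}   \label{eq:equiv}
 E(\gamma t,\gamma y)=E(t,y)\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

\begin{defn}   \label{def:adm}
 Let $U$ be a Riemann surface and $Y$ a complex manifold. A smooth function
 $\vhi:U\times Y\to\RR$ is \emph{admissible} if it is strictly plurisubharmonic on
 each slice $\{t\}\times Y$, and in every holomorphic coordinate $t=s_1+is_2$ on $U$
 we have
 $$\sum_{k=1}^2\bigl(\vhi_{s_ks_k}-|\db\vhi_{s_k}|_\vhi^2\bigr)\ge0.$$
 Here $\db$ acts on $Y$, and for a real function $f$ and local coordinates $z_j$
 on $Y$,
 $$|\db f|_\vhi^2:=\max_{\xi\ne0}\ \frac{|\sum_jf_{z_j}\xi_j|^2}
   {\sum_{j,l}\vhi_{z_j\bar z_l}\xi_j\bar\xi_l}.$$
\end{defn}

Note that positive multiples of admissible functions are admissible. The same
differential operator occurs in the study of harmonic maps into the space of
K\"ahler potentials, see \cite{RZ}.

\begin{thm}   \label{thm:var}
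 Let $Y$ be a smooth isotropic subvariety of the irreducible locus of $X_d$. Then
 $E$ is admissible on $\tilde B\times Y$.
\end{thm}

\begin{proof}
We work near a given point, with coordinates $t$ on $\tilde B$ and $z$ on $Y$
vanishing there. Let $(V,D)$ be the flat bundle at that point, with its harmonic
metric $h$, and write $D=D^h+\Psi$. Let $\Omega^k$ denote the smooth $k$-forms
with values in $\End V$. We write $\alpha^\dagger$ for the adjoint of $\alpha$, and
$\alpha_+,\alpha_-$ for its Hermitian and skew-Hermitian parts. On $\Omega^1$ we use
the Hermitian product $(\alpha,\beta)=\int\tr(\alpha\wedge*\beta^\dagger)$, where
$*$ is the complex linear Hodge operator at $t=0$.

Represent the nearby points of $Y$ by a holomorphic family of flat connections
$$D_z=D+a+b+O(|z|^3),$$
with $a=a(z)$ linear and $b=b(z)$ quadratic. After a gauge transformation
holomorphic in $z$ we may assume that $a(z)$ is orthogonal to $D\Omega^0$. The map
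$z\mapsto a(z)$ is injective. Let $T$ be its image.

Represent the nearby complex structures by smooth Beltrami differentials
$t\mu+t^2\mu'+\cdots$ depending holomorphically on $t$, for instance by means of
the Ahlfors--Weill section \cite{AW}. For a Beltrami differential $\nu$ and a local
coordinate $x$ on $\Sigma$ put
$$M_\nu(p\,dx+q\,d\bar x):=\bar\nu q\,dx+\nu p\,d\bar x.$$
The operator $M_\nu$ is self-adjoint, commutes with $\dagger$, and satisfies
$M_{i\nu}=*M_\nu$ and $|M_\nu\alpha|=|\nu||\alpha|$. Expressing $\alpha$ in terms
of $dx+\nu\,d\bar x$ and its conjugate, we find that its squared norm in the
complex structure defined by $\nu$ is
\begin{equation}   \label{eq:norm}
 \int_\Sigma\frac{|\alpha-M_\nu\alpha|^2}{1-|\nu|^2}
 =\|\alpha\|^2-2(M_\nu\alpha,\alpha)+2\|M_\nu\alpha\|^2+O(\|\nu\|_\infty^3).
\end{equation}
Put $v:=M_\mu\Psi$ and $v_t:=M_{t\mu}\Psi=s_1v+s_2{*v}$. These forms are Hermitian.

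Varying the metric is equivalent to replacing $D_z$ by
$$e^{-\sigma}D_ze^{\sigma}=D+(a+D\sigma)+
  \bigl(b+[a,\sigma]+\half[D\sigma,\sigma]\bigr)+\cdots$$
with $\sigma\in\Omega^0$ Hermitian. Let $F(t,z,\sigma)$ be the energy of $h$ for
this connection in the complex structure $t$, so that $E=\min_\sigma F$. Since $h$
is harmonic, the linear part of $F$ does not involve $\sigma$. By~\eqref{eq:norm}
its quadratic part is
$$\begin{aligned}
 F_2={}&\|(a+D\sigma)_+\|^2
   +2\re\bigl(b+[a,\sigma]+\half[D\sigma,\sigma],\Psi\bigr)\\
  &-4\re(a+D\sigma,v_t)+2\|v_t\|^2-2(M_{t^2\mu'}\Psi,\Psi).
\end{aligned}$$
Now $(D\sigma)_-=[\Psi,\sigma]$, and hence
$\re([\alpha,\sigma],\Psi)=\re(\alpha_-,(D\sigma)_-)$ for all $\alpha\in\Omega^1$.
So the terms in the first line which involve $\sigma$ add up to
$$2\re(a,D\sigma)+\|D\sigma\|^2=\|D\sigma\|^2.$$
Moreover $\|a_+\|^2=\half\|a\|^2+\half\re(a,a^\dagger)$, where $(a,a^\dagger)$ is
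holomorphic in $z$. Therefore
$$F_2=\half\|a\|^2+\|D\sigma\|^2-4\re(a+D\sigma,v_t)+2\|v_t\|^2
  +\re\bigl(Q(z)+\lambda t^2\bigr)$$
for some holomorphic quadratic form $Q$ and some $\lambda\in\CC$.

The form $\|D\sigma\|^2$ is elliptic, and by irreducibility its kernel consists of
the constant scalars, which do not affect $F$. By the implicit function theorem the
minimizer $\sigma$, normalized by $\int\tr\sigma=0$, depends smoothly on $(t,z)$.
Thus $E$ is smooth, and its quadratic part is $E_2=\min_\sigma F_2$. Let $p_0$ be the
real orthogonal projection onto the $L^2$-closure of
$\{D\sigma\mid\sigma=\sigma^\dagger\}$. Then
$$E_2=\half\|a\|^2-4\re(a,v_t)+2\|v_t\|^2-4\|p_0v_t\|^2
  +\re\bigl(Q(z)+\lambda t^2\bigr).$$
The Levi form of $E$ on $Y$ is therefore $\half\|a\|^2$, which is positive definite.
Writing $p_T$ for the orthogonal projection onto $T$, we read off that
$$\begin{aligned}
 E_{s_1s_1}+E_{s_2s_2}&=8\bigl(\|v\|^2-\|p_0v\|^2-\|p_0{*v}\|^2\bigr),\\
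 |\db E_{s_1}|_E^2+|\db E_{s_2}|_E^2&=8\bigl(\|p_Tv\|^2+\|p_T{*v}\|^2\bigr).
\end{aligned}$$
Let $\Lambda$ be the $L^2$-closure of the orthogonal sum $T\oplus D\Omega^0$. Then
$\|p_0\alpha\|^2+\|p_T\alpha\|^2\le\|p_\Lambda\alpha\|^2$ for all $\alpha$, so it
remains to show that
\begin{equation}   \label{eq:bessel}
 \|p_\Lambda v\|^2+\|p_\Lambda{*v}\|^2\le\|v\|^2.
\end{equation}

The form $\omega$ vanishes on $T$ because $Y$ is isotropic, and hence on $\Lambda$
by Stokes' theorem. The map $J\alpha:=*\alpha^\dagger$ is an antilinear isometry with
$J^2=-1$ and $(\alpha,J\beta)=-\omega(\alpha,\beta)$. So $\Lambda$ is orthogonal to
$J\Lambda$. As $v$ is Hermitian we have $*v=Jv$, whence
$\|p_\Lambda{*v}\|=\|p_{J\Lambda}v\|$. Now \eqref{eq:bessel} is Bessel's inequality.
\end{proof}

\begin{rem}
 When $Y$ is a point we recover the subharmonicity of the energy proved by Toledo
 \cite{To}; see To\v si\'c \cite{Ts} for the case of equality. For flat sections of
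 the Hodge bundle, isotropy plays a related role in Forni's formulas for the
 variation of the Hodge norm \cite{Fo}.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on the energy}   \label{sec:growth}

We next compare $E$ with $r^2$. In this section and the following one, $C$ denotes a
positive constant which may change from line to line. We begin with the lower bound.

\begin{lem}   \label{lem:lower}
 For each $t\in\tilde B$ there exist $\delta,C>0$ such that
 $E(t,y)\ge\delta\,r(y)^2-C$ for all irreducible $y\in X_d$.
\end{lem}

\begin{proof}
Let $w$ be one of the words defining the coordinates on $X_d$. Choose an immersed
annulus in $\Sigma$ whose circles represent $w$. By Fubini's theorem and the
Cauchy--Schwarz inequality, $\int|\Psi|\le C\sqrt{E(t,y)}$ along one of these circles.
The holonomy along it has norm at most $\exp\int|\Psi|$ in the harmonic metric. So
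the trace of $w$ has absolute value at most $d\exp(C\sqrt{E(t,y)})$.
\end{proof}

For the upper bound we need two facts about matrices.

\begin{lem}   \label{lem:small}
 \begin{enumerate}[\rm(a)]
  \item There is a constant $C$ such that every $y\in X_d$ is the class of a
   semisimple representation $\rho$ with $\|\rho(s)\|\le Ce^{r(y)}$ for all $s\in S$.
  \item Let $\theta$ be a semisimple representation of degree $d$ of a group with a
   finite symmetric generating set. There exist $\kappa$, depending only on $d$, and
   $C$, depending on $\theta$, with the following property. If $\rho$ has the same
   character as $\theta$ and the generators have norm at most $R\ge1$ under $\rho$,
   then there is $k\in\GL_d(\CC)$ with $\|k^{\pm1}\|\le CR^\kappa$ such that the
   generators have norm at most $C$ under $k^{-1}\rho k$.
 \end{enumerate}
\end{lem}

\begin{proof}
The conjugacy class of a semisimple tuple is closed, so in (a) we may choose
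$(\rho(s))_{s\in S}$ of minimal Euclidean norm in its class. The tuples of minimal norm
in their class form a closed cone. If all our coordinate traces vanish at a point of
this cone, then the closure of its class contains $0$, so the point is $0$. By
compactness of the unit sphere and homogeneity,
$\|\rho(s)\|\le C\max_w|\tr\rho(w)|^{1/|w|}$, where $w$ runs over the coordinate
words and $|w|$ is the length. This proves (a).

In (b), after a unitary change of basis $\rho$ is block upper triangular with diagonal
blocks $k_j\theta_jk_j^{-1}$, where the $\theta_j$ are the irreducible constituents of
$\theta$ in some order. By Burnside's theorem the images under $\theta_j$ of the
words of length at most $d^2$ span the full matrix algebra. So conjugation by $k_j$
has norm at most $CR^{d^2}$, and after scaling $k_j$ we get
$\|k_j^{\pm1}\|^2\le CR^{d^2}$. Conjugating by the block diagonal matrix with blocks
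$k_j$, we arrange that the diagonal blocks are the $\theta_j$ and that all other blocks
of the generators have norm at most $R':=CR^{d^2+1}$, where $C\ge1$. Finally we
conjugate by the block scalar matrix with entries $1,R'^{-1},R'^{-2},\ldots$, which
divides each block above the diagonal by at least $R'$.
\end{proof}

The point of the following estimate is that the set $U_\delta$ does not depend on the
$\cW$-class.

\begin{prop}   \label{prop:upper}
 For every $\delta>0$ there is a non-empty open set $U_\delta\subset\tilde B$ with the
 following property. For each $t\in U_\delta$ and each $\cW$-class $\cC\subset X_d$
 there is a constant $C$ such that
 $$E(t,y)\le\delta\,r(y)^2+C\qquad\text{for all irreducible }y\in\cC.$$
\end{prop}

\begin{proof}
Near a node of the singular fibre the family is given by an equation $xx'=\tau^e$,
where $\tau$ is a coordinate on $B$ at $0$ and $e\ge1$. So for any $M>0$ there is a
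non-empty open set of $t\in\tilde B$ for which, after an isotopy, each of the annuli
joining the pieces is conformal to $(\RR/\ZZ)\times[0,M]$. Fix such a $t$ and a class
$\cC$. Below, $C$ may depend on $M$, $t$ and $\cC$, but $\kappa_1,\kappa_2$ do not.

Choose a base point in each piece $P_i$, a path joining it to the base point of
$\Sigma$, and free generators of $\pi_1(P_i)$. For each annulus $A$, with ends on
$P_i$ and $P_j$, choose a path between their base points which runs through $P_i$,
crosses $A$ once, and then runs through $P_j$. These choices are made once and for all.

Let $y\in\cC$ be irreducible and let $\rho$ be as in Lemma~\ref{lem:small}(a). Its
character on $\pi_1(P_i)$ depends only on $\cC$. By Lemma~\ref{lem:small}(b) there is
a metric $h_i$ on the fibre over the base point of $P_i$ which the generators of
$\pi_1(P_i)$ move a distance at most $C$ in $\cH$, and whose distance from the
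transported standard metric is at most $\kappa_1r(y)+C$. Hence the transport of $h_i$
along the path chosen for $A$ has distance at most $\kappa_2r(y)+C$ from $h_j$.

Each $P_i$ is homotopy equivalent, by a Lipschitz map, to a wedge of circles
corresponding to the free generators. Extend $h_i$ along these circles by geodesics in
$\cH$ and pull back. This gives a metric over $P_i$ with Lipschitz constant at most
$C$, and so with energy at most $C$.

Over $A=(\RR/\ZZ)\times[0,M]$ we join the two boundary values by a geodesic of constant
speed along each vertical segment. The end points of this geodesic are at distance at
most $\kappa_2r(y)+C$. Indeed, up to homotopy the segment differs from the chosen path
only by paths of bounded length in $P_i$ and $P_j$. The horizontal derivative of the
resulting metric is at most $C$, by convexity of the distance in $\cH$. So the energy
over $A$ is at most
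$$C^2M+\frac{(\kappa_2r(y)+C)^2}{M}.$$
If there are $l$ annuli we conclude that $E(t,y)\le(2l\kappa_2^2/M)\,r(y)^2+C$. It
suffices to take $M\ge2l\kappa_2^2/\delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bergman determinants}   \label{sec:berg}

In this section $Y$ is any smooth connected affine variety of dimension $n\ge1$. For a
continuous function $\vhi:Y\to\RR$ let $H(\vhi)$ be the Hilbert space of holomorphic
$n$-forms $f$ on $Y$ with
$$\|f\|_\vhi^2:=\int_Y|f|^2e^{-\vhi}<\infty,\qquad\text{where }
  |f|^2=i^{n^2}f\wedge\bar f.$$
Fix distinct points $y_1,\ldots,y_N\in Y$, and a basis of the line of $n$-forms at each
of them. Evaluation defines a bounded linear map $\ell:H(\vhi)\to\CC^N$, and we set
$$\Delta(\vhi):=\det(\ell\ell^*).$$
This is the determinant of the values of the Bergman kernel at the pairs $(y_i,y_j)$.
If $K$ is a fixed compact neighbourhood of the points, the mean value inequality gives
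\begin{equation}   \label{eq:trivial}
 \|\ell\|^2\le C\exp\bigl(\max_K\vhi\bigr),
\end{equation}
with $C$ independent of $\vhi$.

The following is an adaptation of Berndtsson's argument in \cite{Be}. His theorem
assumes that $\vhi$ is plurisubharmonic in all variables jointly, which admissible
functions need not be, so we give the proof.

\begin{prop}   \label{prop:sub}
 Let $U$ be a connected Riemann surface and $\vhi$ an admissible function on
 $U\times Y$. Then $t\mapsto\log\Delta(\vhi(t,\cdot))$ is subharmonic on $U$, or
 identically $-\infty$.
\end{prop}

\begin{proof}
Exhaust $Y$ by relatively compact Stein open subsets $O$ containing the points $y_j$.
By Montel's theorem the matrices $\ell\ell^*$ formed on $O$ decrease to the one formed
on $Y$. So it suffices to prove the statement on $O$. There the space of square
integrable forms does not depend on $t$, its norm depends smoothly on $t$, and $\ell$
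is surjective.

Fix a point $t=0$ and use the scalar product at that point. Let $\Pi$ be the orthogonal
projection from square integrable $(n,0)$-forms onto holomorphic ones. Write the
squared norm at $t$ as $(A_tf,f)$. Our determinant is then that of
$G_t:=\ell A_t^{-1}\ell^*$. After composing $\ell$ with a constant invertible matrix
we may assume that $G_0=1$. The images $f_1,\ldots,f_N$ of the standard basis under
$\ell^*$ are then orthonormal.

Let a prime denote the derivative at $0$ with respect to $s=s_1$ or $s=s_2$. We have
$$A'f=-\Pi(\vhi_sf),\qquad
  (A''f,f)=\|\vhi_sf\|^2-\int_O\vhi_{ss}|f|^2e^{-\vhi}.$$
Further $G'=-\ell A'\ell^*$ and $G''=\ell(2A'^2-A'')\ell^*$, and
$\tr(G'^2)=\sum_{i,j}|(A'f_j,f_i)|^2\le\sum_j\|A'f_j\|^2$. Therefore
$$\begin{aligned}
 (\log\det G)''&=\tr G''-\tr(G'^2)\ge\sum_j\bigl(\|A'f_j\|^2-(A''f_j,f_j)\bigr)\\
 &=\sum_j\Bigl(\int_O\vhi_{ss}|f_j|^2e^{-\vhi}-\|(1-\Pi)(\vhi_sf_j)\|^2\Bigr).
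\end{aligned}$$
Now $(1-\Pi)(\vhi_sf_j)$ is the solution of least norm of the equation
$\db u=\db\vhi_s\wedge f_j$. H\"ormander's estimate for $(n,1)$-forms on a Stein
manifold with strictly plurisubharmonic weight (see \cite[Ch.~VIII, Thm.~6.1]{Dem})
states that
$$\|(1-\Pi)(\vhi_sf_j)\|^2\le\int_O|\db\vhi_s|_\vhi^2\,|f_j|^2e^{-\vhi}.$$
Summing over $s=s_1,s_2$ and using Definition~\ref{def:adm}, we see that the Laplacian
of $\log\det G_t$ is non-negative.
\end{proof}

We now estimate $\Delta$ for small multiples of a weight growing like $r^2$. It is
essential that the number of points required depends only on the degree and the
dimension.

\begin{prop}   \label{prop:asym}
 Assume that $Y$ is a dense open subset of an irreducible closed subvariety
 $\bar Y\subseteq\CC^L$ of degree $e$, and let $N>e^{n+1}$. There is a dense Zariski open
 subset $Y'\subseteq Y$ such that the following holds for any distinct points
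 $y_1,\ldots,y_N\in Y'$, any continuous function $u:Y\to\RR$ and any $\delta>0$.
 \begin{enumerate}[\rm(a)]
  \item If $u-\delta r^2$ is bounded above, then
   $\limsup_{\eps\to0^+}\eps\log\Delta(\eps u)\le-1/\delta$.
  \item If $u-\delta r^2$ is bounded below, then
   $\liminf_{\eps\to0^+}\eps\log\Delta(\eps u)>-\infty$.
 \end{enumerate}
\end{prop}

\begin{proof}
A general linear projection $q:\bar Y\to\CC^n$ has its centre at infinity disjoint from
the projective closure of $\bar Y$. So it is finite of degree $e$, and after scaling it
satisfies
$$|q(y)|\le|y|\le C(1+|q(y)|).$$
Choose a linear form $x$ on $\CC^L$ which separates the points of a general fibre. There
is a hypersurface $Z\subset\CC^n$ such that $Y':=q^{-1}(\CC^n\setminus Z)$ lies in $Y$,
$q$ is an unramified covering on $Y'$, and $x$ separates the points of all its fibres.
Put $dz=dz_1\wedge\cdots\wedge dz_n$. In what follows the constants $C$ are
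independent of $\eps\in(0,1]$, of $f$ and of $R$.

We first prove (a). For $f\in H(\eps u)$ write $f=F\,q^*dz$ on $Y'$, and define
$$F_k(z):=\sum_{q(y)=z}x(y)^kF(y)\qquad(0\le k<e,\ z\in\CC^n\setminus Z).$$
Let $R\ge3$. Over the ball $|z|<R$ we have $|x|\le CR$ and
$u\le\delta(\log R+C)^2$, so
\begin{equation}   \label{eq:trace}
 \int_{|z|<R}|F_k|^2\le CR^{2e-2}\exp\bigl(\eps\delta(\log R+C)^2\bigr)\,
 \|f\|_{\eps u}^2.
\end{equation}
In particular the $F_k$ are locally square integrable, and hence extend
holomorphically across $Z$.

Let $H_0\subseteq H(\eps u)$ consist of those $f$ for which all $F_k$ vanish to order
at least $e$ at the origin. Its codimension is at most $e\cdot e^n<N$. For $f\in H_0$
and large $R$, the Schwarz lemma and the mean value inequality give
$$|F_k(q(y_j))|^2\le CR^{-2e}\max_{|z|\le R/2}|F_k|^2
  \le CR^{-2e}\int_{|z|<R}|F_k|^2.$$
By inverting a Vandermonde matrix, $F(y_j)$ is a fixed linear combination of the
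$F_k(q(y_j))$. Combining this with \eqref{eq:trace} and taking
$\log R=1/(\eps\delta)$, we obtain for small $\eps$
$$|\ell f|^2\le CR^{-2}\exp\bigl(\eps\delta(\log R+C)^2\bigr)\|f\|_{\eps u}^2
  \le C\exp\Bigl(-\frac1{\eps\delta}\Bigr)\|f\|_{\eps u}^2\qquad(f\in H_0).$$
If $\Delta(\eps u)\ne0$, then $(\ker\ell)^\perp$ has dimension $N$ and so meets $H_0$
non-trivially. Thus the smallest eigenvalue of $\ell\ell^*$ is at most
$C\exp(-1/(\eps\delta))$. The other eigenvalues are at most $C$ by
\eqref{eq:trivial}, and (a) follows.

For (b) choose polynomials $Q_i$ on $\CC^L$ which vanish at $y_j$ exactly when $j\ne i$.
Scale them so that $\ell$ maps the forms $f_i:=Q_i\,q^*dz$ to the standard basis of
$\CC^N$. Push the integral forward to $\CC^n$ and substitute $\tau=\log(1+|z|)$. This
gives
$$\|f_i\|_{\eps u}^2\le C\int_0^\infty\exp(C\tau-\eps\delta\tau^2)\,d\tau
  \le\exp(C/\eps).$$
So every unit vector of $\CC^N$ has a preimage of squared norm at most
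$N\exp(C/\eps)$. Hence all eigenvalues of $\ell\ell^*$ are at least
$N^{-1}\exp(-C/\eps)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degenerating families}   \label{sec:fam}

We are now ready for the proofs of the two main theorems. We write $\psi^*$ for the
upper semicontinuous regularization of a function $\psi$. We need the theorem of
Brelot--Cartan \cite[\S3.4]{Ra}: if $(\psi_k)$ is a sequence of subharmonic functions on
a connected Riemann surface which is locally uniformly bounded above, then
$(\sup\psi_k)^*$ and $(\limsup\psi_k)^*$ are subharmonic or identically $-\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:fam}]
By Lemma~\ref{lem:classes}(a) and (b) it is enough to show that all $\cW$-classes are
finite, as we may then take $W=W_d$ and $c=c_d$. Suppose not, and let $d$ be minimal
such that some $\cW$-class in $X_d$ has an irreducible component $\bar Y$ of dimension
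$n\ge1$. By Lemma~\ref{lem:classes}(c), $\bar Y$ contains irreducible representations.
Let $Y\subseteq\bar Y$ be as in Proposition~\ref{prop:iso}. Then $E$ is admissible on
$\tilde B\times Y$ by Theorem~\ref{thm:var}.

For every $\gamma\in\Gamma$ the variety $\gamma\bar Y$ is again a component of a
$\cW$-class, so it has degree at most $c_d$. Put $N:=c_d^{\,n+1}+1$, and let
$(\gamma Y)'\subseteq\gamma Y$ be the open subset given by
Proposition~\ref{prop:asym}. As $\Gamma$ is countable, we can choose distinct points
$y_1,\ldots,y_N\in Y$ with $\gamma y_j\in(\gamma Y)'$ for all $j$ and all
$\gamma\in\Gamma$. Using these points, define
$$\psi_k(t):=\frac1k\log\Delta\Bigl(\frac1kE(t,\cdot)|_Y\Bigr),\qquad
  \psi(t):=\limsup_{k\to\infty}\psi_k(t)\qquad(t\in\tilde B).$$
By Lemma~\ref{lem:lower} and Proposition~\ref{prop:asym}(b) we have $\psi(t)>-\infty$
for all $t$. For large $k$ the $\psi_k$ are subharmonic by
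Proposition~\ref{prop:sub}. By \eqref{eq:trivial} they are at most $C/k$ on any given
compact set. So $\psi^*$ is subharmonic and $\psi^*\le0$.

Let $\delta>0$, let $t$ lie in the set $U_\delta$ of Proposition~\ref{prop:upper}, and
let $\gamma\in\Gamma$. Since $\gamma Y$ lies in a $\cW$-class, \eqref{eq:equiv} shows
that
$$E(\gamma^{-1}t,y)=E(t,\gamma y)\le\delta\,r(\gamma y)^2+C\qquad(y\in Y),$$
with $C$ depending on $t$ and $\gamma$. The determinant $\Delta$ is unchanged if we
transport the weight, the points and the chosen bases along the isomorphism
$\gamma:Y\to\gamma Y$. So Proposition~\ref{prop:asym}(a), applied to $\gamma Y$, gives
$\psi(\gamma^{-1}t)\le-1/\delta$. As $U_\delta$ is open, the same bound holds for
$\psi^*$.

Now consider
$$\Phi:=\Bigl(\sup_{\gamma\in\Gamma}\ \psi^*\circ\gamma^{-1}\Bigr)^*.$$
This is a $\Gamma$-invariant subharmonic function on $\tilde B$ with
$$-\infty<\Phi\le0\ \text{ everywhere},\qquad\Phi\le-1/\delta\ \text{ on }U_\delta.$$
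It descends to $B^*$, which is a compact Riemann surface with finitely many points
removed. Being bounded above, it extends subharmonically over these points (see
\cite[\S3.6]{Ra}), so it is constant by the maximum principle. But this constant is
finite and at most $-1/\delta$ for every $\delta>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pants}]
Take a stable curve of genus $g$ with $3g-3$ nodes. The moduli stack of stable curves
is smooth, and the singular curves form a divisor in it \cite[Thm.~5.2]{DM}. In an
\'etale chart choose a smooth connected curve $B$ which meets this divisor exactly in a
point representing our stable curve. The pieces for the resulting family $\cX\to B$ are
pairs of pants. Hence $\cW$ consists of pants elements, and Theorem~\ref{thm:fam}
applies.
\end{proof}

We record what Theorem~\ref{thm:fam} says about the action of the monodromy.

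\begin{cor}   \label{cor:inv}
 Let $\cX\to B$ be as in Theorem~\ref{thm:fam}, and let $Y\subseteq X_d$ be a
 $\Gamma$-invariant subset. If the members of $Y$ have only finitely many different
 characters on each of the groups $\pi_1(P_1),\ldots,\pi_1(P_m)$, then $Y$ is finite.
\end{cor}

\begin{proof}
By invariance, the trace of any $w\in\cW$ takes only finitely many values on $Y$. Apply
this to the finitely many elements of $W$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Consequences and examples}   \label{sec:cons}

We start with the corollary from the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
Let $\chi$ be the character of a representation of degree $d$, and let $K$ be the field
generated by its values on $W$. The conjugates of $\chi$ under $\Aut(\CC/K)$ are
characters of semisimple representations with the same traces on $W$. So there are at
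most $c$ of them, which gives (a).

For (b), let $k$ be algebraically closed of characteristic $0$ or $p>d$. For two
representations of $\pi$ of degree $d$ over $k$, the words in $S$ of length at most
$2d^2$ span the image of $k\pi$ in the product of the two matrix algebras. By the
Brauer--Nesbitt theorem the semisimplifications are thus isomorphic if and only if the
traces agree on these words. So the assertion for $k$ is that among any $c+1$
representations with the same traces on $W$, two have the same traces on all words of
length at most $2d^2$. This is a first order sentence in the language of fields. It
holds in $\CC$, hence in all algebraically closed fields of large characteristic.
\end{proof}

\begin{cor}   \label{cor:red}
 Let $G$ be a complex reductive group. There is a bound, depending only on $g$ and $G$,
 for the number of conjugacy classes of completely reducible homomorphisms $\pi\to G$
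 which send each pants element into a prescribed conjugacy class of $G$.
\end{cor}

\begin{proof}
Embed $G$ in some $\GL_d(\CC)$. By a theorem of Vinberg \cite{Vi} the induced morphism
from the $G$-character variety of $\pi$ to $X_d$ is finite, so its fibres have bounded
size. Now apply Theorem~\ref{thm:pants}.
\end{proof}

Next let $F$ be a cocompact Fuchsian group. Call an element of $F$ a pants element if it
is represented, up to conjugacy, by a loop inside a member of some pants decomposition
of the quotient surface with its cone points removed.

\begin{cor}   \label{cor:fuchs}
 Theorem~\ref{thm:pants} remains true with $\pi$ replaced by any cocompact Fuchsian
 group $F$.
\end{cor}

\begin{proof}
Let $\pi$ be a torsion-free normal subgroup of finite index in $F$. If $F$ is a triangle
group, every element is a pants element and there is nothing to prove. Otherwise choose,
as in the proof of Theorem~\ref{thm:pants}, a family of pointed curves in which the
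quotient surface, marked at the cone points, degenerates along a pants decomposition.
The stack of admissible $F/\pi$-covers is proper over the stack of stable pointed curves
and \'etale over the smooth locus \cite{ACV}. So after a finite base change, and after
deleting finitely many points of the base, this family is covered by a family as in
Theorem~\ref{thm:fam} whose general fibre is the surface belonging to $\pi$. Its pieces
and their translates cover pairs of pants of the quotient, so $\cW$ consists of pants
elements of $F$.

A semisimple representation of $F$ has semisimple restriction to $\pi$, and it is a
direct summand of the representation induced from that restriction. So each restriction
arises from boundedly many representations of $F$, and Theorem~\ref{thm:fam} gives the
claim.
\end{proof}

\begin{rem}   \label{rem:simple}
 Let $\pi'<\pi$ be of finite index, and let $\cW'\subseteq\pi$ be closed under
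 conjugation. The linear characters of $\pi'$ trivial on $\cW'\cap\pi'$ form an
 algebraic group, whose dimension is the codimension of the span of $\cW'\cap\pi'$ in
 $H_1(\pi',\QQ)$. The representations of $\pi$ induced from them all have the same
 traces on $\cW'$, and induction is finite-to-one.
 \begin{enumerate}[\rm(a)]
  \item If $\cW'$ is the set of pants elements, Theorem~\ref{thm:pants} forces this
   group to be finite. So we recover the theorem of \cite{BPS}. In the same way
   Corollary~\ref{cor:fuchs} gives it for branched covers.
  \item If $\cW'$ is the set of powers of simple closed curves, then by \cite{Kl} the
   group has positive dimension for suitable $\pi'$. So Theorem~\ref{thm:pants} is false
   for simple closed curves.
 \end{enumerate}
\end{rem}

\begin{rem}   \label{rem:notinj}
 The finite ambiguity does occur, in every genus. Let $p$ be an odd prime, $Q$ the largest
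 quotient of $\pi$ of exponent $p$ and class $2$, and $H=H_1(\Sigma,\FF_p)$. The
 intersection form identifies the derived subgroup $Q'$, a quotient of $\bigwedge^2H$,
 with the space of self-adjoint operators on $H$ modulo scalars. Up to sign, a separating
 curve corresponds to the projection onto the homology of one side. The commutator of two
 disjoint curves corresponds to a nilpotent operator.

 A pair of pants has $0$, $1$ or $3$ separating boundary circles. Accordingly its image
 in $Q$ meets $Q'$ in the span of one nilpotent operator, of one projection, or of two
 commuting projections. In each case all eigenvalues lie in $\FF_p$. Let $z\in Q'$
 correspond to $A\oplus A^{\mathrm t}$ in a symplectic basis, where $A$ is a
 $g\times g$-matrix with an eigenvalue outside $\FF_p$. Then no non-trivial power of $z$
 is the image of a pants element. So the regular representation of $Q$ and the sum of $p$
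 copies of the regular representation of $Q/\langle z\rangle$ have the same traces on all
 pants elements, but they are not isomorphic.
\end{rem}

Our argument gives no explicit value for $c$, because the set $W$ is produced by the
noetherian property. It also leaves open the case of small characteristic, and that of
punctured surfaces with boundary monodromy of infinite order.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{ACV} D. Abramovich, A. Corti, A. Vistoli, Twisted bundles and admissible
covers. \emph{Comm. Algebra} {\bf31} (2003), 3547--3618.

\bibitem{AW} L. Ahlfors, G. Weill, A uniqueness theorem for Beltrami equations.
\emph{Proc. Amer. Math. Soc.} {\bf13} (1962), 975--978.

\bibitem{Be} B. Berndtsson, Curvature of vector bundles associated to holomorphic
fibrations. \emph{Ann. of Math.} {\bf169} (2009), 531--560.

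\bibitem{BPS} M. Boggi, A. Putman, N. Salter, Generating the homology of covers of
surfaces. \emph{Bull. Lond. Math. Soc.} {\bf56} (2024).

\bibitem{BCL} M. Bridgeman, R. Canary, F. Labourie, Simple length rigidity for Hitchin
representations. \emph{Adv. Math.} {\bf360} (2020), 106901.

\bibitem{CG} N. Chriss, V. Ginzburg, \emph{Representation Theory and Complex Geometry}.
Birkh\"auser, Boston, 1997.

\bibitem{Co} K. Corlette, Flat $G$-bundles with canonical metrics.
\emph{J. Differential Geom.} {\bf28} (1988), 361--382.

\bibitem{De} P. Deligne, Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES} {\bf40}
(1971), 5--57.

\bibitem{DM} P. Deligne, D. Mumford, The irreducibility of the space of curves of given
genus. \emph{Publ. Math. IH\'ES} {\bf36} (1969), 75--109.

\bibitem{Dem} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}.
Institut Fourier, Grenoble, 2012.

\bibitem{Ey} P. Eyssidieux, Sur la convexit\'e holomorphe des rev\^etements lin\'eaires
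r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe. \emph{Invent. Math.}
{\bf156} (2004), 503--564.

\bibitem{Fo} G. Forni, Deviation of ergodic averages for area-preserving flows on
surfaces of higher genus. \emph{Ann. of Math.} {\bf155} (2002), 1--103.

\bibitem{Fu} W. Fulton, \emph{Intersection Theory}. Second edition, Springer, Berlin,
1998.

\bibitem{Go} W. M. Goldman, The symplectic nature of fundamental groups of surfaces.
\emph{Adv. Math.} {\bf54} (1984), 200--225.

\bibitem{GX} W. M. Goldman, E. Z. Xia, Ergodicity of mapping class group actions on
$\mathrm{SU}(2)$-character varieties. In: \emph{Geometry, Rigidity, and Group Actions},
Univ. Chicago Press, 2011, 591--608.

\bibitem{Hi} N. J. Hitchin, The self-duality equations on a Riemann surface.
\emph{Proc. London Math. Soc.} {\bf55} (1987), 59--126.

\bibitem{Kl} A. Klukowski, Simple closed curves, non-kernel homology and Magnus
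embedding. Preprint, 2023.

\bibitem{KS} T. Koberda, R. Santharoubane, Quotients of surface groups and homology of
finite covers via quantum representations. \emph{Invent. Math.} {\bf206} (2016),
269--292.

\bibitem{LR} B. Lasell, M. Ramachandran, Observations on harmonic maps and singular
varieties. \emph{Ann. Sci. \'Ecole Norm. Sup.} {\bf29} (1996), 135--148.

\bibitem{MP} J. Malestein, A. Putman, Simple closed curves, finite covers of surfaces,
and power subgroups of $\mathrm{Out}(F_n)$. \emph{Duke Math. J.} {\bf168} (2019),
2701--2726.

\bibitem{Pr} C. Procesi, The invariant theory of $n\times n$ matrices.
\emph{Adv. Math.} {\bf19} (1976), 306--381.

\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}. Cambridge
University Press, 1995.

\bibitem{RZ} Y. A. Rubinstein, S. Zelditch, Bergman approximations of harmonic maps into
the space of K\"ahler metrics on toric varieties. \emph{J. Symplectic Geom.} {\bf8}
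(2010), 239--265.

\bibitem{To} D. Toledo, Hermitian curvature and plurisubharmonicity of energy on
Teichm\"uller space. \emph{Geom. Funct. Anal.} {\bf22} (2012), 1015--1032.

\bibitem{Ts} O. To\v si\'c, Non-strict plurisubharmonicity of energy on Teichm\"uller
space and Hitchin fibration. \emph{Int. Math. Res. Not.} (2024).

\bibitem{Vi} E. B. Vinberg, On invariants of a set of matrices. \emph{J. Lie Theory}
{\bf6} (1996), 249--269.

\end{thebibliography}

\end{document}
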